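\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\epsilon}

\title{Robust Proper Learning of Log-concave Distributions\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider robust proper learning of log-concave distributions on $\R^d$. The learner sees samples from an arbitrary distribution and must return a log-concave density that fits it almost as well, in total variation distance, as any log-concave density does. A polynomial time algorithm was known for $d=1$. We give one for every $d$.

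From $n=(2d)^{O(d)}\eps^{-(d+4)/2}$ samples of a distribution $P$, our algorithm computes in time $n^{O(1)}$ a log-concave density $h$ with $\dtv(h,P)\le C\cdot\opt+\eps$, where $\opt$ is the distance from $P$ to the family. Neither $C$ nor the exponent of the running time depends on $d$, and the power of $\eps$ is optimal. The main step is a dimension-free constant-factor approximation algorithm for finding the nearest convex set under a log-concave measure.
\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

A density estimator for a family $\mathcal D$ should use few samples and little time. It should be \emph{robust}, meaning that it remains accurate when the data come from a distribution that is only close to $\mathcal D$. In shape-constrained inference it should also be \emph{proper}, meaning that its output belongs to $\mathcal D$, because later stages of an analysis depend on the shape. A log-concave estimate, for instance, has convex level sets and log-concave marginals, and its mode can be found by convex optimization.

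Diakonikolas, Kane and Stewart \cite{DKS16} met all four requirements for log-concave distributions on the line, and asked for an extension to higher dimensions. Since then the multivariate problem has been solved with one or another requirement dropped. There are robust proper estimators that nobody knows how to compute efficiently, an efficient proper estimator that is not robust, and an efficient noise-tolerant estimator that is not proper.

The obstacle is a fitting problem: given a function that is close in $L_1$ to a log-concave density, find such a density. This problem is not convex. On the line it yields to dynamic programming, since a value and a slope summarize everything to the left of a point. In $\R^d$ there is no such summary. Moreover, taking convex hulls can amplify a small amount of corrupted mass by a factor that grows with $d$. We show that the fitting problem can nevertheless be solved efficiently, losing only an absolute constant.

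\subsection{Our Results and Comparison to Prior Work}

\begin{definition}
A function $f:\R^d\to\R_+$ is \emph{log-concave} if $f=e^{-\phi}$ for a lower semicontinuous convex $\phi:\R^d\to(-\infty,\infty]$. We write $\mathcal{LC}_d$ for the set of log-concave probability densities on $\R^d$.
\end{definition}

\begin{theorem}[Main Result]\label{thm:main}
There are an absolute constant $C$ and an algorithm with the following guarantee. Let $d\ge1$, let $\eps\in(0,1)$, and let $P$ be any probability distribution on $\R^d$. The algorithm draws
\[
n=(2d)^{O(d)}\,\eps^{-(d+4)/2}
\]
samples from $P$, runs in time $n^{O(1)}$, and outputs $h\in\mathcal{LC}_d$ such that, with probability at least $9/10$,
\[
\dtv(h,P)\le C\cdot\opt+\eps,\qquad\text{where }\opt=\inf_{f\in\mathcal{LC}_d}\dtv(f,P).
\]
All implied constants are absolute.
\end{theorem}

Equivalently, $n$ samples and $\poly(n,d)$ time give error $C\cdot\opt+(2d)^{O(1)}n^{-2/(d+4)}$. The rate $n^{-2/(d+4)}$ is optimal for each $d$, even if $\opt=0$ and time is unlimited (\cite{DL01} for $d=1$, \cite{KDR19} for $d\ge2$). The hypothesis is explicit. The algorithm lists the inequalities defining a polytope $K'\subset\R^{d+1}$, and $h(x)$ is proportional to $\int \one[(x,t)\in K']\,e^{-t}\,dt$.

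The table compares the closest results, for error $\eps$ in total variation.

\begin{center}\small
\begin{tabular}{l|l|l|l|l}
 & samples & efficient & proper & robustness\\ \hline
\cite{DKS16}, $d=1$ only & $O(\eps^{-5/2})$ & yes & yes & $O(\opt)+\eps$\\
\cite{DKS17} & $\widetilde O_d(\eps^{-(d+5)/2})$ & not known & yes & $3\,\opt+\eps$\\
\cite{DLS19} & $\widetilde O_d(\eps^{-(d+2)})$ & yes & no & Huber contamination\\
MLE \cite{ADSSV19,KDR19}, $d\ge4$ & $\widetilde O_d(\eps^{-(d+1)})$ & yes & yes & none\\
Theorem \ref{thm:main} & $O_d(\eps^{-(d+4)/2})$ & yes & yes & $O(\opt)+\eps$
\end{tabular}
\end{center}

To our knowledge, no polynomial time robust proper learner was known even for $d=2$. The best earlier sample bound, $\widetilde O_d(\eps^{-(d+4)/2})$ \cite{KDR19}, has extra logarithmic factors and comes without an efficient algorithm. We regard the absolute constant $C$ as the main point of the theorem. It means that a fixed fraction of corruption is tolerated in all dimensions at once.

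\subsection{Related Work}

\paragraph{Distribution Learning.}
Minimum distance estimators \cite{DL01} and $\rho$-estimators \cite{BB18} are robust in great generality, but they are defined by optimization problems with no general efficient solution. On the line, minimum distance estimation can be made efficient through piecewise polynomial approximation \cite{CDSS14,ADLS17}. Compton and Li \cite{CL26} recently extended this approach to Hellinger distance. For high-dimensional parametric families, a standard tool is the \emph{filter} of \cite{DKKLMS16}, which repeatedly down-weights the data by a score that outliers carry disproportionately. We use this template with a new score.

\paragraph{Prior Work on Learning Log-concave Distributions.}
The multivariate maximum likelihood estimator (MLE) was developed in \cite{CSS10}. Its Hellinger risk was bounded in \cite{KS16,CDSS18,KDR19}, and Axelrod et al.\ \cite{ADSSV19} showed how to compute it in polynomial time. One distant outlier can ruin it. For the related problem of multivariate convex regression, Kur and Putterman \cite{KP22} gave a minimax optimal estimator that runs in polynomial time for fixed $d$.

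\subsection{Overview of our Techniques}

As in \cite{DKS16}, we first compute a non-proper estimate $g$ and then fit a log-concave density to it. Under the measure $d\mu=e^{-t}\,dx\,dt$, the $L_1$ distance between two functions equals the measure of the symmetric difference of the epigraphs of their negative logarithms. So we are given a set $S$ close to an unknown convex set $K$, and we must find a convex set close to $S$.

We minimize the exponential loss familiar from boosting \cite{FS97}, essentially $\int_S(e^{\psi}-1)\,d\mu+\int_{S^c}e^{-\psi}\,d\mu$, over convex functions $\psi\ge0$. This is a convex program. A small value makes $\{\psi\le1\}$ a good answer. If the value is larger, we show that the outliers $S\setminus K$ carry a constant share of the score $\psi e^{\psi}$, so filtering makes progress.

The proof tests the optimality of $\psi$ against a convex function $\xi$ that vanishes on $K$. For this to work, $\xi$ must not concentrate on a small part of $K^c$, since that part could consist of outliers. The distance to $K$ can fail this requirement. Our structural result (Lemma~\ref{lem:witness}) says that the facets of $K$ can always be rescaled so that their maximum $\xi$ has mean $1$ and exponential tails on $K^c$. This is the source of the dimension-free constant.

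The filter works only while the loss is below a small constant, and initially the loss may be exponentially large in $d$. We therefore deform the instance slowly. We begin with a measure under which $S$ is essentially one grid cube, and move to $\mu$ along a martingale that keeps the corruption rate small. This is a coin-flipping version of stochastic localization \cite{Eld13}, run backwards.

To obtain the optimal sample size we also need a suitable $g$. We interpolate the gauge function of the epigraph on a grid, in the spirit of classical polytope approximation \cite{Dud74,BI75}. In each thin cone the resulting pieces are linearly ordered. They can therefore be fitted by a shortest path computation, as in the univariate algorithms of \cite{CDSS14,DKS16}.

\subsection{Organization}
Section~\ref{sec:prelim} collects notation and basic facts. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:disc} lists open questions. The appendix contains the deferred proofs, including the non-proper learner.

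\section{Preliminaries}\label{sec:prelim}

We write $|x|$ for the Euclidean norm and $\|x\|$ for the $\ell_\infty$ norm. Lipschitz constants are Euclidean unless stated otherwise. We identify a density with its measure. Algorithms use unit-cost real arithmetic, including $\exp$ and $\ln$, and uniform random reals. We use Pr\'ekopa's theorem \cite{Pre73}, that marginals of log-concave functions are log-concave, without further comment. The symbol $\mathcal E$ denotes an exponential random variable with mean $1$.

\begin{lemma}\label{lem:1d}
If $Y\ge0$ has a log-concave density and mean $1$, then $\E\Phi(Y)\le\E\Phi(\mathcal E)$ for every convex $\Phi$ on $[0,\infty)$.
\end{lemma}

This is a standard case of the Karlin--Novikoff cut criterion \cite{KN63}. The density of $Y$ exceeds $e^{-y}$ on an interval and nowhere else, and the two densities have equal mass and mean.

\begin{lemma}\label{lem:dilate}
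Let $\Omega\subset\R^m$ be a box and $d\mu=\one_\Omega e^{-V}dx$, where $V$ is $\Lambda$-Lipschitz. Put $\Gamma=m+\Lambda\,\diam\,\Omega$. For convex $K\subseteq\Omega$, $x_0\in K$ and $\lambda\ge0$,
\[
\mu\big(x_0+(1+\lambda)(K-x_0)\big)\le e^{\Gamma\lambda}\mu(K).
\]
\end{lemma}
\begin{proof}
The map $x\mapsto x_0+(x-x_0)/(1+\lambda)$ sends the dilate into $K$, has Jacobian $(1+\lambda)^{-m}$, and moves points of $\Omega$ by at most $\lambda\,\diam\,\Omega$.
\end{proof}

Fix $D=(2d)^c$, where $c$ is a large absolute integer. We call $f\in\mathcal{LC}_d$ \emph{well placed} if
\[
f(x)\le D^de^{-\|x\|/D}\ \text{ for all }x,\qquad f(x)\ge D^{-d}\ \text{ for }\|x\|\le2/D.
\]
For such $f$, let $E=\{(x,t):e^{-t}\le f(x)\}$ and $t_0=d\ln D$. The set $E$ is closed and convex, and $\int_Ee^{-t}\,dx\,dt=1$. Also,
\begin{equation}\label{eq:tail}
\|x\|\le D(t+t_0)\ \text{ on }E,\qquad \int_Ee^{t/2}e^{-t}\,dx\,dt=2\int\sqrt f\le D^{O(d)}.
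\end{equation}

\begin{lemma}\label{lem:frame}
Let $f\in\mathcal{LC}_d$ and $\dtv(f,P)\le1/2$. From $2^{O(d)}$ samples of $P$ one can compute, in time $2^{O(d)}$, a list of $2^{O(d)}$ invertible affine maps such that, with probability at least $0.99$, the image of $f$ under one of them is well placed.
\end{lemma}

The proof is in Appendix~\ref{app:frame}.

\section{Proof of Theorem \ref{thm:main}: Our Algorithm and its Analysis}\label{sec:main}

\subsection{Convex Witnesses with Exponential Tails}

In this subsection $q$ is a bounded, compactly supported log-concave function on $\R^m$. We let $K=\{x:\ell_i(x)\le0\text{ for all }i\}$, where $\ell_1,\dots,\ell_k$ are distinct affine functions with unit gradients.

\begin{lemma}\label{lem:witness}
There are $a_1,\dots,a_k\ge0$ such that $\xi=\max(0,a_1\ell_1,\dots,a_k\ell_k)$ satisfies
\[
\int_{K^c}\Phi(\xi)\,dq\le q(K^c)\,\E\Phi(\mathcal E)\qquad\text{for every convex }\Phi\text{ on }[0,\infty).
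\]
\end{lemma}
\begin{proof}
We may assume $q(K^c)>0$. Discard every $\ell_i$ with $q(\ell_i>0)=0$. For $a\ge0$ write $\xi_a=\max(0,\max_ia_i\ell_i)$ and
\[
J(a)=\int_{K^c}(\xi_a-\ln\xi_a)\,dq\in(0,\infty].
\]
By Fatou's lemma, $J$ is lower semicontinuous. It is finite at $a=(1,\dots,1)$, because each $\ln|\ell_i|$ is locally integrable. Since $u-\ln u\ge u/2$, we have $J(a)\ge\frac{a_i}2\int\max(\ell_i,0)\,dq$ for each $i$. Hence $J$ has a minimizer $a$. Put $\xi=\xi_a$.

As $J(a)$ is finite, $\xi>0$ almost everywhere on $K^c$ with respect to $q$. So the sets
\[
C_i=\{x:\ a_i\ell_i(x)>0,\ \ a_i\ell_i(x)\ge a_j\ell_j(x)\text{ for all }j\}
\]
partition $K^c$ up to $q$-null sets. Each $C_i$ is \emph{convex}, and $\xi$ is \emph{affine} on it.

Replace $a_i$ by $e^sa_i$. Where $\xi>0$, the logarithm of the new function is $1$-Lipschitz in $s$, and its derivative at $s=0$ is $\one_{C_i}$ almost everywhere. Dominated convergence and minimality give $\int_{C_i}(\xi-1)\,dq=0$. Thus, if $q(C_i)>0$, the law of $\xi$ under $q$ conditioned on $C_i$ is log-concave with mean $1$. Apply Lemma~\ref{lem:1d} to each cell and sum.
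\end{proof}

The algorithm needs a witness with bounded slope. This costs only a thin layer around $K$. For $r>0$ let $K_r=\{x:\ell_i(x)\le r\text{ for all }i\}$.

\begin{proposition}\label{prop:witness}
There is a convex $(1/r)$-Lipschitz function $\xi\ge0$ that vanishes on $K$ and satisfies
\[
\int\xi\,dq\ge0.6\,q(K_r^c),\qquad\int\xi^2e^{2\xi/5}\,dq\le11\,q(K^c).
\]
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:witness} to $K_r$, obtaining $\xi_0=\max(0,\max_ia_i(\ell_i-r))$. Put $a_i'=a_i/(1+a_ir)\le1/r$ and $\xi=\max(0,\max_ia_i'\ell_i)$. Each $a_i'\ell_i$ is a convex combination of $a_i(\ell_i-r)$ and $1$. Therefore
\[
\min(\xi_0,1)\le\xi\le\max(\xi_0,1).
\]
The first bound follows by taking $\Phi(u)=-\min(u,1)$, since $\E\min(\mathcal E,1)=1-1/e$. For the second take $\Phi(u)=u^2e^{2u/5}$. Then $\Phi(\xi)\le\Phi(1)+\Phi(\xi_0)$ on $K^c$, and $\Phi(1)+\E\Phi(\mathcal E)=e^{2/5}+2/0.6^3<11$.
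\end{proof}

\subsection{Main Algorithm}

Let $\Omega=[0,R]^m$, with $R$ an integer, be divided into unit cubes. Let $d\mu=\one_\Omega e^{-V}dx$, where $V$ is convex and $\Lambda$-Lipschitz, $\Lambda\ge1$. Let $S$ be a nonempty union of cubes, and write $S^c=\Omega\setminus S$. For a polytope $K\subseteq\Omega$, let $B(K)$ be the union of the cubes in which $\one_S\ne\one_K$ on a set of positive volume.

\begin{theorem}[Convex Rounding]\label{thm:round}
There are an absolute constant $C_0$ and a randomized algorithm that, given $S$, $\Lambda$, $\eta\in(0,1)$ and an oracle for $V$, runs in time $(2mR\Lambda/\eta)^{O(m)}$. It either reports failure or outputs a polytope $K'\subseteq\Omega$ with
\[
\mu(K'\triangle S)\le C_0\,\eta\,\mu(S).
\]
If some polytope $K$ has $\mu(B(K))\le\eta\,\mu(S)$, it fails with probability at most $0.01$.
\end{theorem}

Normalize $\mu(S)=1$, and fix such a $K$. Write $B=B(K)$, so that $S\triangle K\subseteq B$ up to a null set. We may assume that $\eta$ is below a small absolute constant, since otherwise $K'=\emptyset$ will do. With $\Gamma$ as in Lemma~\ref{lem:dilate}, set
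\[
r=\frac{\eta}{8\Gamma},\qquad\kappa=\eta r,\qquad H=1+\frac{\diam\,\Omega}{\kappa},\qquad\gamma=\frac{\eta^2}{8H^2}.
\]
Since $\mu(B)<1$, the polytope $K$ contains a cube. So $K_r$ lies in the dilate of $K$ by $1+2r$ about the center of that cube. As $\mu(K)\le2$, Lemma~\ref{lem:dilate} gives
\begin{equation}\label{eq:layer}
\mu(K_r\setminus K)\le\eta.
\end{equation}

A \emph{weight} is a function $p:S\to[0,1]$ that is constant on cubes. For convex Lipschitz $\psi:\Omega\to[0,\infty)$ define
\[
F_p(\psi)=\int_Sp\,(e^\psi-1)\,d\mu+\int_{S^c}e^{-\psi}\,d\mu+\kappa\,\Lip(\psi).
\]
Let $F(p)=\inf_\psi F_p(\psi)$ and $Z(p)=\int_S(1-p)\,d\mu$. Note that $F$ is nondecreasing in $p$, and that $F(p')\le2F(p)$ whenever $p'\le2p$. Also,
\begin{equation}\label{eq:cert}
\mu(S\cap\{\psi>1\})\le Z(p)+F_p(\psi),\qquad\mu(S^c\cap\{\psi\le j\})\le e^jF_p(\psi)\quad(j\ge0).
\end{equation}
If $Z(p)\le1/4$ and $F_p(\psi)\le1$, then $\min\psi\le1$ and $\Lip(\psi)\le1/\kappa$, so $\psi\le H$.

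\begin{lemma}\label{lem:solve}
Suppose $Z(p)\le1/4$ and $F(p)\le1/2$. In deterministic time $(2mR\Lambda/\eta)^{O(m)}$ one can compute a maximum of affine functions $\psi\ge0$ with $F_p(\psi)\le F(p)+\gamma$. In the same time one can compute $F_p(\psi)$ and $Z(p)$ to within $\gamma$, and a function $\tau\ge0$ on $S$ that is constant on cubes, vanishes where $p$ does, and satisfies
\[
\sum_{\text{cubes }Q\subseteq S}\Big|\int_Q(\tau-p\,\psi e^\psi)\,d\mu\Big|\le\eta.
\]
\end{lemma}

This is a routine discretization, given in Appendix~\ref{app:solve}. The next lemma shows that $\tau$ is a good score for filtering.

\begin{lemma}\label{lem:filter}
There is an absolute constant $C_1\ge1$ with the following property. If $Z(p)\le F(p)$ and $C_1\eta\le F(p)\le1/50$, then
\[
0<\int_S\tau\,d\mu\le C_1\int_{S\cap B}\tau\,d\mu.
\]
\end{lemma}
\begin{proof}
Let $\psi$ be as in Lemma~\ref{lem:solve}, and put
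\[
F=F_p(\psi)\le\tfrac1{40},\qquad\delta=\int_{S^c}e^{-\psi}d\mu,\qquad A=\int_{S^c}\psi e^{-\psi}d\mu,\qquad T=\int_Sp\,\psi e^\psi d\mu.
\]
Let $dq=e^{-\psi}d\mu$. This measure is log-concave and $q\le\mu$. Let $\xi$ be given by Proposition~\ref{prop:witness} for $q$, $K$ and $r$. On $\Omega$ we have $\psi,\xi\le H$, and $\kappa\Lip(\xi)\le\eta$.

\emph{Optimality conditions.} Put $s=\eta/(4H^2)$, and compare $\psi$ with $(1-s)\psi$ and with $\psi+s\xi$. Use $e^u\le1+u+u^2$ for $|u|\le1$, and $\int_Spe^\psi d\mu+\delta\le2$. The second-order terms contribute at most $2s^2H^2=s\eta/2$, and $\gamma=s\eta/2$. Dividing by $s$ gives
\begin{align}
T+\kappa\Lip(\psi)&\le A+\eta,\label{eq:opt1}\\
\int_{S^c}\xi\,dq&\le\int_Sp\,\xi e^\psi\,d\mu+2\eta.\label{eq:opt2}
\end{align}

\emph{The total score is $O(\delta)$.} The function $G(t)=\mu(\psi\le t)$ is log-concave. By \eqref{eq:cert} and $Z(p)\le F$, we have $1/2\le G(1)\le2$ and $G(2)-G(1)\le10F$. Log-concavity then gives, for all $t\ge1$,
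\[
G(t)-G(1)\le2(e^{20Ft}-1)\le40Ft\,e^{t/2}.
\]
Since $\psi^2e^{-\psi}\le\int_\psi^\infty t^2e^{-t}dt$, it follows that
\[
\int_{S^c}\psi^2e^{-\psi}d\mu\le\delta+\int_1^\infty t^2e^{-t}\big(G(t)-G(1)\big)\,dt=O(F).
\]
By Cauchy--Schwarz, $A=O(\sqrt{\delta F})$. Now $e^\psi-1\le\psi e^\psi$ and \eqref{eq:opt1} give $F\le A+\delta+\eta$. For $C_1\ge2$ this forces $\delta=\Omega(F)$. Hence $T\le A+\eta=O(\delta)$. The implied constants do not depend on $C_1$.

\emph{The outliers have score $\Omega(\delta)$.} Let $M=q(K^c)$. Then $M\ge\delta-\eta$, so for large $C_1$ we have $M\ge\delta/2$ and $M\ge10^4\eta$. By Cauchy--Schwarz and Proposition~\ref{prop:witness},
\[
I:=\int_B\xi e^{\xi/5}\,dq\le\sqrt{11\eta M}.
\]
The function $\xi$ vanishes on $S\setminus B$. Together with \eqref{eq:layer}, this bounds the left side of \eqref{eq:opt2} from below by $0.6(M-\eta)-I$. For the right side, separate the cases $\xi\le10\psi$ and $\xi>10\psi$ to get
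\[
\xi e^\psi\le10\,\psi e^\psi+\xi e^{\xi/5}e^{-\psi}.
\]
Therefore
\[
10\int_{S\cap B}p\,\psi e^\psi d\mu\ \ge\ 0.6M-2.6\eta-2\sqrt{11\eta M}\ \ge\ M/2.
\]
Since $B$ is a union of cubes, $\int_{S\cap B}\tau\,d\mu\ge M/20-\eta\ge M/25$. On the other hand, $\int_S\tau\,d\mu\le T+\eta=O(M)$. Taking $C_1$ large enough finishes the proof.
\end{proof}

Set $\theta=1/200$, and assume $\eta\le\theta/(30C_1)$. The following procedure improves a moderately good weight. It restores the missing mass gradually, so that the loss stays in the range where Lemma~\ref{lem:filter} applies.

\medskip\noindent
\fbox{\parbox{0.96\linewidth}{
{\bf Algorithm} {\tt Improve}\\
Input: a weight $a$ with $Z(a)+F(a)\le\theta/2$.
\begin{enumerate}
\item Let $w\equiv1$, and let $\beta$ be the largest power of $2$ that is at most $\eta e^{-H}$.
\item Let $p=w\cdot\max(a,\beta)$. Use Lemma~\ref{lem:solve} to compute $\psi$, $\tau$, and an estimate $\widehat F$ within $\eta$ of $F(p)$. Let $\Theta=\theta$ if $\beta<1$, and $\Theta=2C_1\eta$ if $\beta=1$.
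\item If $\widehat F>\Theta$, replace $w$ by $w-t\tau$, with $t$ maximal subject to $w-t\tau\ge0$. Go to 2.
\item If $\beta<1$, double $\beta$ and go to 2. Otherwise return $p$ and $\psi$.
\end{enumerate}
}}
\medskip

\begin{proposition}\label{prop:improve}
If $\mu(B)\le\eta$, then {\tt Improve} halts in time $(2mR\Lambda/\eta)^{O(m)}$ with $Z(p)+F(p)\le4C_1\eta$.
\end{proposition}
\begin{proof}
We show by induction that $F(p)\le3\theta$ and
\begin{equation}\label{eq:inv}
\int_S(1-w)\,d\mu\le C_1\int_{S\cap B}(1-w)\,d\mu\le C_1\eta.
\end{equation}
Initially $F(p)\le F(a)+\beta e^H\le\theta$. Step 3 does not increase $F(p)$. Step 4 doubles $\beta$ only if $F(p)\le\theta+\eta$, and it at most doubles $F(p)$.

By \eqref{eq:inv}, we have $Z(p)\le\theta/2+C_1\eta$ when $\beta<1$, and $Z(p)\le C_1\eta$ when $\beta=1$. So whenever $w$ is updated in Step 3, $F(p)\ge\Theta-\eta\ge\max(Z(p),C_1\eta)$. Lemma~\ref{lem:filter} then shows that the update preserves \eqref{eq:inv}.

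Each update sets $w$ to zero on a new cube, so there are at most $R^m$ updates. There are $O(H+\ln(1/\eta))$ doublings. At the end, $Z(p)\le C_1\eta$ and $F(p)\le2C_1\eta+\eta$.
\end{proof}

It remains to supply a starting weight.

\medskip\noindent
\fbox{\parbox{0.96\linewidth}{
{\bf Algorithm} {\tt Round}
\begin{enumerate}
\item Draw $X$ from $\mu$ restricted to $S$. Let $\pi_j(x)=\frac14+\frac{x_j}{2R}$. For each coordinate $j$, flip $N=\poly(2mR\Lambda)$ coins with heads probability $\pi_j(X)$.
\item Let $\mu_0=\mu$. If the $k$-th flip concerns coordinate $j$, let $\mu_k$ be proportional to $\pi_j\,\mu_{k-1}$ after heads and to $(1-\pi_j)\,\mu_{k-1}$ after tails, with $\mu_k(S)=1$.
\item Let $p=\one_Q$, where $Q$ is the cube of $S$ that is heaviest under $\mu_{mN}$.
\item For $k=mN,\dots,1,0$, run {\tt Improve} on $p$ with the measure $\mu_k$, obtaining a new $p$ and $\psi$. In every call use $\eta'=20\eta$ and $\Lambda'=\Lambda+2mN$ in place of $\eta$ and $\Lambda$.
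\item If the computed value of $Z(p)+F_p(\psi)$ is at most $5C_1\eta'$, output $K'=\{\psi\le1\}$. Otherwise, or if some step is undefined or exceeds its time bound, report failure.
\end{enumerate}
}}
\medskip

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Any output satisfies $\mu(K'\triangle S)=O(\eta)$, by \eqref{eq:cert} and the test in Step 5. Step 1 can be carried out by rejection sampling from a fine histogram. The time bound follows from Proposition~\ref{prop:improve}. It remains to bound the failure probability when $\mu(B)\le\eta$. We may assume $\eta'\le\theta/(30C_1)$. Below, $r,\kappa,\Gamma$ are defined from $\eta'$ and $\Lambda'$.

Each $\mu_k$ is log-concave with a $\Lambda'$-Lipschitz log-density, and $\mu_k/3\le\mu_{k-1}\le3\mu_k$. The restriction of $\mu_k$ to $S$ is the posterior law of $X$ after $k$ flips. Given the past, the next flip is therefore heads with probability $\int_S\pi_j\,d\mu_k$, which is exactly the normalizing constant used after heads. The same holds for tails. Hence $\mu_k(B)$ is a nonnegative martingale, even though $B$ need not lie in $S$. By Doob's inequality, $\max_k\mu_k(B)\le\eta'$ with probability at least $19/20$.

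Next we show that the last posterior concentrates on one cube. A density on a unit interval with $\Lambda$-Lipschitz logarithm is at most $1+\Lambda$. So $X$ is within distance $\rho$ of the boundary of its cube with probability at most $2m\rho(1+\Lambda)$. Choose $\rho$ to make this $\theta/200$. By Hoeffding's inequality, for a suitable $N=\poly(2mR\Lambda)$ the frequencies of heads determine every coordinate of $X$ to within $\rho$, except with probability $\theta/200$. Thus the flips identify the cube of $X$ except with probability $\theta/100$. By Markov's inequality, $\mu_{mN}(S\setminus Q)\le\theta/4$ with probability at least $24/25$.

Assume that both events occur. Under $\mu_{mN}$ we have $Z(\one_Q)\le\theta/4$. Taking $\psi=\mathrm{dist}(\cdot,Q)/r$ and using Lemma~\ref{lem:dilate},
\[
F(\one_Q)\le\int_0^\infty e^{-t}\big(e^{2\Gamma rt}-1\big)\,dt+\eta'\le2\eta'\le\theta/4.
\]
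So the first call to {\tt Improve} has a valid input. A call with $\mu_k$ returns a weight with $Z+F\le4C_1\eta'$. Under $\mu_{k-1}$ the same weight has $Z+F\le12C_1\eta'\le\theta/2$, so the next call has a valid input too. The last call uses $\mu_0=\mu$, and its output passes the test in Step 5. One run thus fails with probability at most $0.09$, and two independent runs suffice.
\end{proof}

\subsection{Putting Everything Together}

The last ingredient is a sample-optimal non-proper learner. We prove the following in Appendix~\ref{app:improper}.

\begin{theorem}\label{thm:improper}
There is an algorithm that draws $D^{O(d)}\eps^{-(d+4)/2}$ samples from $P$, runs in time $(D/\eps)^{O(d)}$, and outputs a function $g\ge0$ that can be evaluated within the same time bound. If $f$ is well placed and $\dtv(f,P)\le\alpha$, then $\|g-f\|_1=O(\alpha+\eps)$ with probability at least $0.99$.
\end{theorem}

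\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to achieve error $O(\alpha)$ for $\alpha=\opt+\eps$, and then rescale $\eps$. Fix $f\in\mathcal{LC}_d$ with $\dtv(f,P)\le\alpha$. We may assume that $\alpha$ is below a small absolute constant, since otherwise any log-concave output is acceptable. The algorithm outputs a default density if it finds no candidate below.

\emph{Building candidates.} For each affine map from Lemma~\ref{lem:frame}, we work in the corresponding coordinates and compute $g$ by Theorem~\ref{thm:improper}, using fresh samples. Let $d\mu=e^{-t}dx\,dt$, and let $\Omega=[-R_0,R_0]^{d+1}$ with $R_0=D^{O(1)}\ln(2/\eps)$. Divide $\Omega$ into cubes of side $\rho=\eps/R_0^{O(1)}$. Pick a uniform point $(x,t)$ in each cube, and put the cube in $S$ if $e^{-t}\le g(x)$.

After rescaling the cubes to unit size, run Theorem~\ref{thm:round} with $\eta=\eps,2\eps,4\eps,\dots$, as long as $C_0\eta<1$. Keep the polytope $K'$ from the first run that succeeds. If $S$ is empty or no run succeeds, discard this map.

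For $A\subseteq\R^{d+1}$ let $m_A(x)=\int\one_A(x,t)e^{-t}dt$, so that $\|m_A-m_{A'}\|_1\le\mu(A\triangle A')$. The candidate for the $i$-th map consists of the histogram $g_i=m_S/\mu(S)$, the log-concave density $h_i=m_{K'}/\mu(K')$, and the number $e_i=C_0\eta$. Every candidate satisfies $\dtv(g_i,h_i)\le e_i$.

\emph{One candidate is good.} Consider a map $j$ under which $f$ is well placed, with epigraph $E$ as in Section~\ref{sec:prelim}. By \eqref{eq:tail}, $\mu(E\setminus\Omega)\le\eps$. The convex set $E\cap\Omega$ contains the $\ell_\infty$ ball of radius $1/D$ about $(0,t_0+1)$. Hence every cube that meets both $E$ and its complement lies between the dilates of $E\cap\Omega$ by $1-\rho D$ and $1+\rho D$ about that point. By Lemma~\ref{lem:dilate}, these boundary cubes have total measure at most $\eps$.

We have $\mu(\{e^{-t}\le g(x)\}\triangle E)=\|g-f\|_1$, and the density of $\mu$ varies by a factor at most $2$ on a cube. So among the other cubes, those on which $S$ and $E$ disagree have expected total measure at most $2\|g-f\|_1$. Let $K$ be the convex hull of the cubes contained in $E$. With probability at least $0.98$, both $\mu(S\triangle E)$ and $\mu(B(K))$ are $O(\alpha)$, and in particular $\mu(S)\ge1/2$. Theorem~\ref{thm:round} then succeeds for some $\eta=O(\alpha)$ with probability at least $0.99$. In that case $e_j=O(\alpha)$ and $\dtv(g_j,P)=O(\alpha)$.

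\emph{Selection.} We use minimum distance selection \cite{DL01} with a penalty. Return all candidates to the original coordinates, and let $A_{il}=\{g_i>g_l\}$. With probability at least $0.99$, we can estimate the mass of every such set to within $\eps$ under $P$ and under every histogram, using $O(d/\eps^2)$ fresh samples from each. Let $\Delta_i$ be the largest difference between the estimates for $g_i$ and for $P$ over these sets. Output the $h_i$ that minimizes $e_i+\Delta_i$.

We have $\dtv(g_i,g_j)\le\Delta_i+\Delta_j+2\eps$ and $\Delta_j\le\dtv(g_j,P)+2\eps$. Therefore
\[
\dtv(h_i,P)\le e_i+\Delta_i+\Delta_j+2\eps+\dtv(g_j,P)\le e_j+3\,\dtv(g_j,P)+6\eps=O(\alpha).
\]
The total failure probability is below $1/10$. The sample size is $n=(2d)^{O(d)}\eps^{-(d+4)/2}$, and the running time is $(2d/\eps)^{O(d)}=n^{O(1)}$.
\end{proof}

\section{Discussion and Future Directions}\label{sec:disc}

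Theorem~\ref{thm:main} answers the higher-dimensional question of \cite{DKS16} for densities on $\R^d$. Several quantitative questions remain. We have not optimized $C$, which is large, and we do not know whether the factor $3$ of \cite{DKS17} can be reached efficiently. Our running time is a fixed polynomial in $n$, but it is far from linear, and for $d=1$ the algorithm of \cite{DKS16} is faster. The sample size must be exponential in $d$ \cite{KDR19}, whereas our bound carries a factor $(2d)^{O(d)}$. Is robust proper learning possible in time $(2/\eps)^{O(d)}$?

It would also be interesting to obtain the analogous guarantee in Hellinger distance, which would give an efficient substitute for $\rho$-estimators on this family. Finally, Lemma~\ref{lem:witness} relies on continuous log-concavity, and we do not know what replaces it on $\mathbb Z^d$.

\appendix
\section{Omitted Proofs}

\subsection{Proof of Lemma \ref{lem:frame}}\label{app:frame}

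Draw $O(2^d)$ groups of $d+1$ samples. For each affinely independent group $X_0,\dots,X_d$ with barycentric coordinates $\lambda_0,\dots,\lambda_d$, list the map $x\mapsto(\lambda_i(x)-\frac1{d+1})_{i=1}^d$. This construction is affine invariant, so in the analysis we may take $f$ isotropic.

By \cite[Lemma 5.5, Theorem 5.14, Lemma 5.17]{LV07}, the one-dimensional marginals of $f$ have density at most $1$, we have $f\ge2^{-8d}$ on $\{|x|\le1/9\}$, and $f(\{|x|>t\sqrt d\})\le e^{1-t}$. By log-concavity, $f\ge\sqrt{2^{-8d}f(x)}$ on the ball of radius $1/18$ about $x/2$. Comparing the mass of this ball with the tail bound gives
\[
f(x)\le(2d)^{O(d)}e^{-|x|/\sqrt d}.
\]

Since $\dtv(f,P)\le1/2$, the distribution $P$ is a mixture that gives weight at least $1/2$ to a density $\nu\le2f$. So a group comes entirely from $\nu$ with probability at least $2^{-d-1}$. Conditioned on this, with probability at least $1/2$ the following hold for all $i$:
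\begin{itemize}
\item $|X_i|\le100d$, by Chebyshev's inequality;
\item $X_i$ is at distance at least $1/(100d)$ from the affine hull of the other points, by the bound on marginals;
\item $f(X_i)\ge(200d)^{-d}/(100d)$, because the ball of radius $100d$ has volume at most $(200d)^d$.
\end{itemize}
With probability at least $0.99$, some group has these properties. The linear part of its map has norm $(2d)^{O(1)}$, as does the inverse, so the determinant is $(2d)^{\pm O(d)}$. The preimage of the origin has norm at most $100d$. By log-concavity, $f\ge(2d)^{-O(d)}$ on the simplex spanned by the group, and the image of that simplex contains $\{\|x\|\le1/(d(d+1))\}$. So the image of $f$ is well placed if $c$ is large enough. \qed

\subsection{Proof of Lemma \ref{lem:solve}}\label{app:solve}

Divide the unit cubes into subcubes of side $h$, and let $\mathcal X$ be the set of their centers. Use variables $\lambda\in[0,1/\kappa]$ and, for $x\in\mathcal X$, variables $v_x\in[0,H]$ and $g_x\in\R^m$. Impose
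\[
|g_x|\le\lambda,\qquad v_y\ge v_x+\langle g_x,y-x\rangle\qquad(x,y\in\mathcal X).
\]
Minimize $\kappa\lambda$ plus the Riemann sums over $\mathcal X$ of the two integrals in $F_p$, with $v_x$ in place of $\psi(x)$. This is a convex program.

Any $\psi$ with $F_p(\psi)\le1$ gives a feasible point through its values and subgradients. Conversely, a feasible point gives the $\lambda$-Lipschitz function $\psi=\max(0,\max_x(v_x+\langle g_x,\cdot-x\rangle))$, which satisfies $\psi(x)=v_x$ on $\mathcal X$.

On a subcube, $\psi$ and $V$ vary by at most $h\sqrt m\,(\Lambda+1/\kappa)$. So the Riemann sums of $1$, $p$, $pe^\psi$ and $e^{-\psi}$ against $\mu$ have \emph{relative} error of this order. For the functions $\psi$ being compared, these integrals over $S$ or $S^c$, as appropriate, are $O(1)$. Taking $1/h=\poly(2mR\Lambda/\eta)$ therefore makes all errors much smaller than $\gamma$. The same holds for the Riemann sums of $p\,\psi e^\psi$ on the cubes, which define $\tau$, since $\psi\le H$.

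The program has $(R/h)^{O(m)}$ variables and constraints, and its objective and gradients are bounded by $\exp(\poly(2mR\Lambda/\eta))$. The ellipsoid method solves it to the required accuracy in the stated time. \qed

\subsection{Proof of Theorem \ref{thm:improper}}\label{app:improper}

Here $\poly$ stands for $D^{O(1)}$, and $d\mu=e^{-t}dx\,dt$. Up to null sets, $\R^d$ is the disjoint union of $2d$ signed coordinate permutations of the wedge $W=\{x:x_d=\|x\|\}$. We assign shared boundary points to one wedge each and construct $g$ on each wedge separately. All measures and norms on $\R^d$ below are restricted to $W$.

\paragraph{Coordinates.}
The epigraph $E$ contains the $\ell_\infty$ ball of radius $1/D$ about $o=(-e_d/D,\,t_0+1)$. For $y\in\R^{d-1}$, $u\in\R$ and $z>0$, write
\[
(x,t)=o+(y,1,u)/z.
\]
The point $x$ corresponds to $(y,z)$, and $W$ is mapped into $[-1,1]^{d-1}\times(0,D]$. We have $dx=z^{-d-1}dy\,dz$. So the envelope $D^de^{-\|x\|/D}$, and hence $f$, has density at most $D^{O(d)}$ in the coordinates $(y,z)$. The measure $\mu$ has density
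\[
\omega(y,u,z)=z^{-d-2}\exp(-t_0-1-u/z).
\]

Let $b(y,u)$ be the gauge of $E-o$ at $(y,1,u)$. In these coordinates $E=\{z\ge b(y,u)\}$. The function $b$ is convex on $\R^d$, nonincreasing in $u$, and $D$-Lipschitz for the $\ell_\infty$ norm. Put $U=2D(2t_0+1)$. Since $t\ge-t_0$ on $E$, we have $2D\le b(y,-U)\le DU$ for $y\in[-1,1]^{d-1}$.

\paragraph{Stacks.}
Let $1/s$ be a large integer. Divide $[-1,1]^{d-1}$ into cubes of side $s$, and each cube into $(d-1)!$ simplices, breaking ties on shared faces. (For $d=1$ there is one simplex, a point.) Define levels $u_0=-U$ and $u_{j+1}=u_j+s(1+u_j^2)$, stopping at the first $u_J\ge1/s$. At most $2^{-i}/s+1$ levels lie in $[2^i,2^{i+1})$, so $J=O(U/s)$.

Fix a simplex $\sigma$ with vertices $v_0,\dots,v_{d-1}$, and define nodes $\vartheta_{jd+i}=(v_i,u_j)$. The simplices $\mathrm{conv}(\vartheta_k,\dots,\vartheta_{k+d})$, for $0\le k<Jd$, triangulate $\sigma\times[u_0,u_J]$. A \emph{stack} $\zeta$ over $\sigma$ assigns to each node $\vartheta_k$ a multiple $\zeta_k$ of $s^2$ in $[0,DU+1]$, subject to:
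\begin{itemize}
\item[(i)] $\zeta_k\ge2D$ for $k<d$;
\item[(ii)] $\zeta_{k+d}\le\zeta_k$;
\item[(iii)] $|\zeta_{k+1}-\zeta_k|\le2Ds$ when $\vartheta_k$ and $\vartheta_{k+1}$ are on the same level.
\end{itemize}
Let $b_\zeta$ be the piecewise affine interpolant of these values. It is nonincreasing in $u$. Define
\[
u_\zeta(y,z)=\min\{u:b_\zeta(y,u)\le z\},\qquad g_\zeta(x)=\min\big\{D^de^{-\|x\|/D},\ \exp(-t_0-1-u_\zeta/z)\big\},
\]
with $\min\emptyset=\infty$.

Let $A_k$ be the affine function on $\sigma$ that takes the values $\zeta_k,\dots,\zeta_{k+d-1}$ at the corresponding vertices. The \emph{pieces}
\[
T_k=\{A_{k+1}(y)\le z<A_k(y)\}\quad(k<Jd),\qquad T_{Jd}=\{z<A_{Jd}(y)\}
\]
partition the part of $W$ over $\sigma$. On $T_{Jd}$ we have $g_\zeta=0$. Every other nonempty piece $T_k$ is a simplex with vertices $(y(\vartheta_i),\zeta_i)$, $k\le i\le k+d$. If $(y,z)\in T_k$ has barycentric coordinates $\lambda_i$, then $(y,u_\zeta)=\sum_i\lambda_i\vartheta_i$.

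Now let $\zeta'$ be another stack. At such a point, $z-b_{\zeta'}(y,u_\zeta)=\sum_i\lambda_i(\zeta_i-\zeta_i')$. Since $b_{\zeta'}$ is nonincreasing in $u$, on $T_k$ we have
\begin{equation}\label{eq:sign}
g_{\zeta'}\ge g_\zeta\ \text{ where }\textstyle\sum_i\lambda_i(\zeta_i-\zeta'_i)\ge0,\qquad g_{\zeta'}\le g_\zeta\ \text{ elsewhere}.
\end{equation}

Let $\zeta^*_k$ be $b(\vartheta_k)$ rounded up to a multiple of $s^2$. This is a stack. Let $f^*$ be the function that equals $g_{\zeta^*}$ over each $\sigma$. By convexity $b_{\zeta^*}\ge b$, so $f^*\le f$ and the envelope is never active for $f^*$.

\begin{claim}\label{clm:approx}
$\|f-f^*\|_1\le\poly\cdot s^2$.
\end{claim}
\begin{proof}
Put $\varrho=\max(|u|,1/z)$. On $E\cap\{z\le2D\}$ we have $\varrho\le\poly\cdot(1+t+t_0)$. So by \eqref{eq:tail},
\[
\Psi(R):=\mu\big(E\cap\{z\le2D,\ \varrho\ge R\}\big)\le\min\big(1,\,D^{O(d)}e^{-R/\poly}\big).
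\]
In particular $\Psi(1/s)\le\poly\cdot s^2$, so we may ignore the points with $u>u_J$. It remains to bound the measure of
\[
G=\{x\in W,\ \ u_0\le u\le u_J,\ \ b(y,u)\le z<b_{\zeta^*}(y,u)\}.
\]
For $R=2^iU$, $i\ge0$, let $G_R$ be the part of $G$ where $\varrho\le R$ and, if $i>0$, also $\varrho>R/2$.

Take a point of $G_R$, and write $\vartheta=(y,u)$. The nodes of the simplex containing $\vartheta$ lie in the cross-polytope with vertices $\vartheta\pm he_l$, where $h=ds(1+R^2)$. Subtract from $b$ a supporting affine function at $\vartheta$. The difference is nonnegative and convex, so its values at the nodes are bounded by the sum of its values at those vertices. This gives
\[
b_{\zeta^*}(\vartheta)-b(\vartheta)\le s^2+\sum_{l=1}^d\big(b(\vartheta+he_l)+b(\vartheta-he_l)-2b(\vartheta)\big).
\]
The $l$-th summand is nonnegative. Its integral along any line in direction $e_l$ is at most $2Dh^2$, because $b$ is convex and $D$-Lipschitz.

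Tile the $(y,u,z)$-space by cubes of side $\ell=R^{-5}$. For each such cube $Q$,
\[
\mathrm{vol}(G_R\cap Q)\le s^2\ell^d+2dDh^2\ell^{d-1}\le R^{O(1)}s^2\,\mathrm{vol}(Q).
\]
If $Q$ meets $G_R$, let $Q'$ be its translate by $(D+1)\ell$ in the $z$ direction. Then $Q'\subseteq E\cap\{z\le2D\}$ by the Lipschitz bound, and $\varrho\ge R/4$ on $Q'$ if $i>0$. Near these cubes the gradient of $\ln\omega$ is $O(R^3)$, so $\omega$ varies by a constant factor on $Q\cup Q'$. The cubes $Q'$ have disjoint interiors. Hence $\mu(G_U)\le\poly\cdot s^2$, and $\mu(G_R)\le R^{O(1)}s^2\,\Psi(R/4)$ for $i>0$. Summing over $i$ proves the claim.
\end{proof}

\paragraph{Sampling error.}
Couple the $n$ samples from $P$ with independent samples from $f$, so that each pair differs with probability at most $\alpha$. Let $P_n$ and $f_n$ be the two empirical measures, and let $e_W=|P_n-f_n|(W)$. The sum of $\E e_W$ over the $2d$ wedges is at most $2\alpha$.

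Let $\Delta$ be the supremum, over one stack for each $\sigma$ and one halfspace $\Pi_T$ for each piece $T$, of
\[
\sum_T\big(|(f_n-f)(T\cap\Pi_T)|+|(f_n-f)(T\setminus\Pi_T)|\big).
\]

\begin{claim}\label{clm:dev}
$\E\Delta\le\poly\cdot\sqrt{N/n}$ for some $N=D^{O(d)}s^{-d}$.
\end{claim}
\begin{proof}
Tile $[-1,1]^{d-1}\times[0,D]$ by cubes of side $s$. By (ii) and (iii), for $k<Jd$ and $j=\lfloor k/d\rfloor$, the range of $z$ on $T_k$ has length at most $4dDs+\zeta_{jd}-\zeta_{(j+1)d}$. These lengths sum to at most $\poly$. So over each $\sigma$ there are at most $\poly/s$ pairs of a piece and a cube that meet, counting the last piece.

Separating the positive and negative terms now gives $\Delta\le2\sup_{A\in\mathcal A}|(f_n-f)(A)|$. Here $\mathcal A$ consists of the unions of at most $N=D^{O(d)}s^{-d}$ sets, each the intersection of a cube with $d+3$ halfspaces. We take $N$ to be at least the number of cubes.

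Let $\chi\in(0,1/2)$. Scale an affine function on the unit cube so that its largest linear coefficient has absolute value $1$, and round its coefficients. This shows that the halfspaces in a cube are covered by $(d/\chi)^{O(d)}$ brackets of relative volume $\chi$. There are at most $4^N$ multisets of at most $N$ cubes. So $\mathcal A$ is covered by $4^N(d/\chi)^{O(d^2N)}$ brackets, each of $f$-measure at most $N(d+3)\chi s^dD^{O(d)}=D^{O(d)}\chi$.

The $L_2(f)$ bracketing numbers therefore satisfy $\ln N_{[\,]}(\varsigma)\le\poly\cdot N\ln(2/\varsigma)$ for $\varsigma\le1$. The claim follows from the bracketing maximal inequality \cite[Theorem 2.14.2]{VW96}, which for a class of sets states that
\[
\E\sup_{A\in\mathcal A}|(f_n-f)(A)|\le O(n^{-1/2})\int_0^1\sqrt{1+\ln N_{[\,]}(\varsigma)}\,d\varsigma.\qedhere
\]
\end{proof}

\paragraph{The algorithm.}
For $k<Jd$, define the cost of the piece $T_k$ of a stack $\zeta$ to be
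\[
\max_\Pi\big(|(P_n-g_\zeta)(T_k\cap\Pi)|+|(P_n-g_\zeta)(T_k\setminus\Pi)|\big).
\]
Here $\Pi$ ranges over the halfspaces $\{\sum_i\lambda_in_i\ge0\}$ with integers $|n_i|\le(DU+1)/s^2$. Empty pieces cost $0$, and the last piece costs $P_n(T_{Jd})$.

The cost of $T_k$ depends only on $k$ and $\zeta_k,\dots,\zeta_{k+d}$, and the constraints (i)--(iii) are equally local. So a cheapest stack over $\sigma$ is a shortest path in a directed acyclic graph with vertices $(k,\zeta_k,\dots,\zeta_{k+d-1})$. The numbers of simplices, edges and halfspaces are all $(D/s)^{O(d)}$.

The costs involve integrals of explicit functions bounded by $D^{O(d)}$ over subsets of $[-1,1]^{d-1}\times(0,D]$. We estimate them by Monte Carlo integration in time $(D/s)^{O(d)}$. With probability at least $0.999$, the estimates in all wedges are accurate enough that the chosen stacks have total cost within $s^2$ of the minimum in each wedge. Let $g$ be the function they define.

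By \eqref{eq:sign}, on each piece $T$ of $g$ one of the allowed halfspaces $\Pi_T$ separates the signs of $f^*-g$. On a last piece, where $g=0$, we take $\Pi_T$ to be the whole space. Therefore
\begin{align*}
\|g-f^*\|_1&=\sum_T\big(|(f^*-g)(T\cap\Pi_T)|+|(f^*-g)(T\setminus\Pi_T)|\big)\\
&\le\mathrm{cost}(g)+e_W+\Delta+\|f-f^*\|_1.
\end{align*}
Also, $\mathrm{cost}(g)\le\mathrm{cost}(f^*)+s^2\le e_W+\Delta+\|f-f^*\|_1+s^2$. Hence, on $W$,
\[
\|g-f\|_1\le2e_W+2\Delta+3\|f-f^*\|_1+s^2.
\]
Take $s=\sqrt\eps/\poly$ and $n=\poly\cdot N/\eps^2=D^{O(d)}\eps^{-(d+4)/2}$. By Claims~\ref{clm:approx} and~\ref{clm:dev}, the right side summed over the $2d$ wedges has expectation at most $4\alpha+\eps$. Markov's inequality completes the proof. \qed

\end{document}
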